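\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{coro}[teo]{Corollary}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\qed}{\hfill\rule{2mm}{2mm}\medskip}
\newcommand{\pf}{\noindent{\bf Proof}: }

\begin{document}
\title{{\bf A Local-Global Principle for Base Change for $\GL(2)$}}
\author{Claude}
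\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be any number field and $\pi$ any cuspidal automorphic representation of $\GL(2)$ over $F$. Suppose that $\pi$ has a base change to those extensions of $F$ in which the real places split and finitely many other completions are prescribed. We prove that $\pi$ then has a weak base change to every finite extension of $F$. In particular, the problem of weak base change reduces to extensions whose normal closure has the full symmetric group.
\end{abstract}

\section{Introduction}

Langlands proved base change for $\GL(2)$ along cyclic extensions (cf. [L]), and Jacquet, Piatetski-Shapiro and Shalika proved it along cubic ones (cf. [JPSS]). Progress in the non-solvable case goes back to the idea of Hida and Maeda [HM] of transporting the existence of a lift along congruences. In this way Dieulefait [D1] lifted newforms of odd level to totally real Galois fields in which a few small primes split, and later (cf. [D2]) all newforms of weight at least $2$ to all totally real fields. See [CNT] for symmetric powers, and [RQ] for Hilbert modular forms over five real quadratic fields, again under a splitting condition. All these proofs apply modularity lifting theorems over the top field. This restricts its local behaviour, above all at the infinite places.

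We show that restrictions of this kind can always be removed afterwards. The argument uses no Galois representations, so it applies to every base field and every cusp form, algebraic or not.

\begin{teo}\label{teo:main}
Let $F$ be a number field, $\pi$ a cuspidal automorphic representation of $\GL(2,\A_F)$, and $d\geq 2$. Let $T$ be a finite set of finite places of $F$. For $2\leq n\leq d$ and $\p\in T$, let $M_{n,\p}$ be an \'etale $F_\p$-algebra of degree $n$. Assume that $\pi$ has a base change to every extension $K/F$ of degree $n$, $2\leq n\leq d$, such that:
\begin{enumerate}
\item every real place of $F$ splits completely in $K$;
\item $K\otimes F_\p\cong M_{n,\p}$ for every $\p\in T$.
\end{enumerate}
Then $\pi$ has a weak base change to {\bf every} extension of $F$ of degree at most $d$. It agrees with the local base change above every place $\p\notin T$ at which $\pi_\p$ is monomial.
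\end{teo}

The last section contains three consequences: the reduction to $S_n$-extensions, the case of classical newforms, and a form of potential modularity modulo $N$ over an arbitrary number field.

\medskip\noindent
{\bf Remark}: Theorem \ref{teo:main} does not settle base change in general. For Maass forms, or for a general field $F$, we are not able to verify its hypothesis when $d\geq5$. Nor do we identify the lift above the finitely many places that it excludes.

\medskip\noindent
{\bf Remark}: Our orbital integrals are variants of those of Jacquet and Rallis [JR]. Their behaviour under partial Fourier transforms was studied by W. Zhang [Z]. The combination of an induction on the rank with the Weil representation comes from Beuzart-Plessis's proof of their fundamental lemma [BP]. Using Poisson summation on a Lie algebra to isolate one orbit is familiar from Waldspurger [W], and our $p$-adic test functions are microlocal vectors in the spirit of [NV]. What is different here is that the character weighting the orbital integrals is not automorphic.

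\medskip\noindent
{\bf Notation}: After a twist, we assume that $\pi$ has unitary central character $\omega$. We fix a non-trivial character $\psi$ of $\A_F/F$ and compose it with the trace on extensions. Places of $F$, finite or not, are written $\p$, and places of an extension are written $\PP$. We put $\tau=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. For a quasi-character $\chi$ with $|\chi|=|\cdot|^\sigma$ we write $\sigma=\sigma(\chi)$. $L$-functions include their archimedean factors, and $\cS$ denotes a Schwartz space.

\medskip\noindent
{\bf Definitions}:
\begin{enumerate}
\item A {\it base change} (resp. {\it weak base change}) of $\pi$ to $K$ is an isobaric automorphic representation of $\GL(2,\A_K)$ which is the local base change of $\pi$ at every place (resp. at almost every place).
\item We say that $\pi_\p$ is {\it monomial} if it is the representation $\pi(\mu)$ attached to a quasi-character $\mu$ of a quadratic \'etale $F_\p$-algebra. Only special representations, and some supercuspidal ones in residue characteristic $2$, are not monomial.
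\end{enumerate}

\section{Outline of the Proof}

A Whittaker expansion over $K=F[X]/(P)$ is a sum over $\alpha\in K^\times$. Writing $\alpha=Q/P'$ modulo $P$, we identify the pair $(P,\alpha)$ with the rational function $Q/P$. Adding over all $P$ of degree $n$ gives a single sum $\Lambda(\Phi)$ over rational functions of degree $n$, depending on a test function $\Phi(A,v)$ of a matrix and a vector. Two commuting Fourier transforms act on $\Phi$: a transform $W$ in the vector and a transform $\cF$ in the matrix.

The operator $W$ preserves $P$ and acts as the Weyl element of $\GL(2,K)$. So base change in degree $n$ amounts to the $W$-invariance of $\Lambda$. The operator $\cF$ mixes the different $P$. In {\it Phase One} we expand $Q/P$ as a continued fraction and deduce the $\cF$-invariance of $\Lambda$ from base change in degrees {\bf less} than $n$. If $\cF\Phi$ is supported on polynomials satisfying the local conditions of the Theorem, we obtain
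\begin{equation}\label{eq:chain}
\Lambda(\Phi)=\Lambda(\cF\Phi)=\Lambda(W\cF\Phi)=\Lambda(\cF W\Phi)=\Lambda(W\Phi).
\end{equation}
In {\it Phase Two} we construct enough such $\Phi$ to detect any given field. In the {\it Final Phase} we isolate that field in (\ref{eq:chain}) and apply the converse theorem.

\section{{\it Phase One}: a reciprocity law}

We begin over a local field $k$ of characteristic zero, with additive character $\psi$. Let $E$ be a quadratic \'etale $k$-algebra, $\eta$ its quadratic character and $\lambda$ the Weil index of its norm form. Let $\mu$ be a quasi-character of $E^\times$. We assume that either $\mu$ is unitary, or $E=k\times k$ and $|\mu(y_1,y_2)|=|y_1/y_2|^b$ with $|b|<1/2$. In the local discussion we put $\pi=\pi(\mu)$.

Let $K$ be an \'etale $k$-algebra and $K_E=K\otimes_kE$. The base change $\pi_K$ is irreducible and generic, and we recall its construction through the Weil representation ([JL], \S\S1 and 3--6). For $\alpha_0\in K^\times$ and $h\in\cS(K_E)$ put
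\begin{equation}\label{eq:weil}
\varphi_h(\alpha)=|\alpha|^{1/2}\int_{\alpha_0z\bar z=\alpha}h(z)\,\mu(N_{K_E/E}\,z)\,dz,\qquad \alpha\in K^\times,
\end{equation}
using a Haar measure on the group of elements of norm one. These functions lie in the smooth Kirillov model of $\pi_K$, and $\pi_K(\tau)\varphi_h=\gamma\,\varphi_{\hat h}$. Here $\gamma$ is the Weil index of the quadratic form $\tr_{K/k}(\alpha_0z\bar z)$, and $\hat h$ is the Fourier transform for that form. The Mellin transform of $\varphi_h$ at $\chi$ is a Tate integral. Its quotient by $L(1/2,\pi_K\otimes\chi)$ is entire, and at any given $\chi$ it is non-zero for some $h$.

\medskip\noindent{\bf Orbital integrals}: For $n\geq0$ let $V$ run over representatives of the isometry classes of non-degenerate Hermitian $E$-modules of rank $n$, each with a fixed basis. Let $H(V)$ be the space of self-adjoint endomorphisms of $V$, and let
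$$\cX_n=\coprod_V H(V)\times V.$$
If $E=k\times k$, this is the space of triples $(A,u,w)$ formed by a matrix, a column and a row, with $v=(u,w)$ and $\langle v,v\rangle=wu$. We use the measures that are self-dual for $\psi(\tr\,AY)$ and $\psi(\tr_{E/k}\langle v,y\rangle)$. To $x=(A,v)$ we attach
$$R_x=\langle (X-A)^{-1}v,v\rangle=Q/P,\qquad \Delta(x)=\det(v,Av,\dots,A^{n-1}v)\in E,$$
where $P$ is the characteristic polynomial of $A$. Taking a Gram determinant gives $\Delta\bar\Delta\det V=\pm\Res(P,Q)$.

Let $\cR_n$ be the variety of fractions $Q/P$ with $P$ monic of degree $n$, $\deg Q<n$ and $\Res(P,Q)\neq0$. Each $R\in\cR_n(k)$ is attached to exactly one $V$ and one $U(V)$-orbit, which is free; indeed $V$ must be $E[X]/(P)$, with the form determined by $R$. Put
$$dR=\frac{dP\,dQ}{|\Res(P,Q)|},\qquad \kappa(y)=\mu(y)|y\bar y|^{-1/2}\quad(y\in E^\times),\qquad \kappa(x)=\kappa(\Delta(x)).$$
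For $\Phi\in\cS(\cX_n)$, let $O_\Phi(R)\,dR$ be the push-forward to $\cR_n(k)$ of $\Phi(x)\kappa(x)\,dx$. Then
$$O_\Phi(R_x)=|\Res(P,Q)|\int_{U(V)}\Phi(gx)\kappa(gx)\,dg$$
for a fixed Haar measure on $U(V)$. Indeed the Jacobian $dx/(dg\,dP\,dQ)$ is an invertible regular function on $\cR_n$, hence a constant times a power of the resultant, and scaling $v$ shows that the power is zero.

Every $R$ has a representative $x$ of size polynomial in $\|P\|$, $\|Q\|$ and $|\Res|^{-1}$. Moreover $g=(gv,gAv,\dots)(v,Av,\dots)^{-1}$ is recovered from $gx$. Since norm balls in $U(V)$ have polynomial volume growth, $O_\Phi$ is continuous and, for some $C$ and every $N$,
\begin{equation}\label{eq:bound}
|O_\Phi(R)|\ll\max(1,|\Res(P,Q)|^{-1})^C\,(1+\|P\|+\|Q\|)^{-N}.
\end{equation}
If $k$ is archimedean, the implied constant is a Schwartz seminorm of $\Phi$. If not, $(P,Q)$ is bounded on the support of $O_\Phi$.

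Suppose that $k$ is non-archimedean, with ring of integers $\cO$ and residue field of order $\ell$, that $E$ is split, and that $\mu$ and $\psi$ are unramified. We then put
$$\Phi_n^\circ=\prod_{i=1}^n(1-\ell^{-i})^{-1}\cdot{\bf 1}_{\cX_n(\cO)}.$$
Its orbital integral vanishes unless $P$ and $Q$ are integral. In that case it is a sum of terms of absolute value at most $1$, indexed by the $A$-stable lattices between $\cO[A]u$ and the dual of $w\cO[A]$. Hence $|O_{\Phi_n^\circ}|\leq|\Res|^{-n}$.

We define two commuting operators on $\cS(\cX_n)$, both fixing $\Phi_n^\circ$:
\begin{align*}
W\Phi(A,v)&=\lambda^n\,\eta(\det V)\int_V\Phi(A,y)\,\psi(\tr_{E/k}\langle v,y\rangle)\,dy,\\
\cF\Phi(A,v)&=\lambda^{n(n-1)/2}\,\eta(\det V)^{n-1}\int_{H(V)}\Phi(Y,v)\,\psi(\tr\,AY)\,dY.
\end{align*}

Let $\theta$ generate an \'etale algebra $K$ of degree $n$, and let $P$ be its characteristic polynomial. The map $Q/P\mapsto\alpha=Q(\theta)/P'(\theta)$ identifies the points of $\cR_n(k)$ with denominator $P$ with $K^\times$. For $R=R_x$, the element $\alpha=\alpha(x)$ is characterized by $\langle f(A)v,v\rangle=\tr_{K/k}(f(\theta)\alpha)$ for all $f\in k[X]$. We write $O_\Phi(\theta,\alpha)$ for the resulting function of $\alpha$. We write $Z(\Phi,\theta,\chi)$ for its Mellin transform, and put $Z^*=Z/L(1/2,\pi_K\otimes\chi)$.

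\begin{lema}\label{teo:kirillov}
The function $O_\Phi(\theta,\cdot)$ is a finite sum of functions (\ref{eq:weil}), and all functions (\ref{eq:weil}) arise in this way. Moreover
$$O_{W\Phi}(\theta,\cdot)=\pi_K(\tau)\,O_\Phi(\theta,\cdot).$$
If $\Phi=\Phi_n^\circ$ and $P$ is integral with unit discriminant, then $O_\Phi(\theta,\cdot)$ is the normalized spherical vector.
\end{lema}

\pf The measure $dQ/|\Res|$ is a Haar measure $d^\times\alpha$, and for $f\in C_c(K^\times)$ the definition gives
\begin{equation}\label{eq:mellin}
\int O_\Phi(\theta,\alpha)f(\alpha)\,d^\times\alpha=\sum_V\int_{\det(X-A)=P}\int_V\Phi(x)\kappa(x)f(\alpha(x))\,dv\,\frac{dA}{dP}.
\end{equation}
Each $A$ occurring here makes $V$ a free $K_E$-module of rank one, and
$$\alpha(A,zv)=z\bar z\,\alpha(A,v),\qquad\Delta(A,zv)=N_{K_E/E}(z)\,\Delta(A,v).$$
Choose measurably a generator $v_A$, of size polynomial in $\|A\|$, such that $\alpha_0=\alpha(A,v_A)$ lies in a fixed set of representatives of $K^\times$ modulo norms from $K_E^\times$. Up to a constant, the $A$ with a given $\alpha_0$ contribute $\varphi_h$, where
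$$h(z)=\int\Phi(A,zv_A)\,\kappa(A,v_A)\,\frac{dA}{dP}.$$
This integral converges in $\cS(K_E)$. We get every $h$ by taking $\Phi(A,zv_A)=f_1(A)h(z)$, with $f_1$ of small support on which $v_A$ is smooth.

The map $z\mapsto zv_A$ is an isometry from the form $\tr_{K/k}(\alpha_0z\bar z)$ to the form $\langle v,v\rangle$, whose Weil index is $\lambda^n\eta(\det V)$. This proves the formula for $W$. In the unramified case the lattices counted above are the ideals of $\cO[\theta]$ dividing $\alpha$, and their weighted sum is the usual formula for the spherical Whittaker function. \qed

Every $R\in\cR_n(k)$ with $q=\lim_{X\to\infty}XR\neq0$ can be written uniquely as
\begin{equation}\label{eq:cf}
R=\frac{q}{X-a-R_1},\qquad q\in k^\times,\quad a\in k,\quad R_1\in\cR_{n-1}(k).
\end{equation}
Both $\cR_0$ and $\cX_0$ are a point.

\begin{lema}\label{teo:euclid}
To $\Phi\in\cS(\cX_n)$ and $q\in k^\times$ one can attach $\Phi^q\in\cS(k\times\cX_{n-1})$ such that:
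\begin{enumerate}
\item $O_\Phi(R)=O_{\Phi^q(a,\cdot)}(R_1)$ for $R$ as in (\ref{eq:cf});
\item $(\cF\Phi)^q$ is obtained from $\Phi^q$ by applying the Fourier transform in $a$ and the operator $W\cF$ on $\cX_{n-1}$;
\item $(\Phi_n^\circ)^q={\bf 1}_\cO\otimes\Phi_{n-1}^\circ$ if $q$ is a unit.
\end{enumerate}
\end{lema}

\pf Let $\langle v,v\rangle=q$. The space $v^\perp$, with the form $q^{-1}\langle\ ,\ \rangle$, is isometric to one of our spaces $V_1$ of rank $n-1$. For fixed $q$, the spaces $V$ and $V_1$ determine each other, and $\det V_1=q^{-n}\det V$ modulo norms. Choose measurably such an isometry $s(v):V_1\to v^\perp$, of size polynomial in $\|v\|$. We use the same $s$ for $\Phi$ and $\cF\Phi$.

Write $Av=av+v_1$ with $v_1\in v^\perp$, and let $A_1$ be the compression of $A$ to $v^\perp$. Through $s(v)$, this identifies $H(V)$ with the space of triples $(a,A_1,v_1)$ in $k\times H(V_1)\times V_1$. If $Y$ corresponds to $(a',Y_1,y_1)$, then
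\begin{equation}\label{eq:trace}
\tr\,AY=aa'+\tr\,A_1Y_1+\tr_{E/k}\langle v_1,y_1\rangle_{V_1}.
\end{equation}
In particular the identification preserves measures. Put $x_1=(A_1,v_1)$. Schur's complement formula says that $R_x$ and $R_{x_1}$ are related by (\ref{eq:cf}), and column operations give $\Delta(x)=\det(v,s(v))\,\Delta(x_1)$. Define
$$\Phi^q(a,x_1)=|q|\int_{\langle v,v\rangle=q}\Phi(A,v)\,\kappa(\det(v,s(v)))\,\frac{dv}{dq}.$$
The integral converges in the Schwartz space.

If $R_1=Q_1/P_1$, then $Q=qP_1$ and $P=(X-a)P_1-Q_1$. Therefore
$$dP\,dQ=|q|^{n-1}dq\,da\,dP_1\,dQ_1,\qquad \Res(P,Q)=\pm q^n\Res(P_1,Q_1).$$
Thus $dR=|q|^{-1}dq\,da\,dR_1$, and (1) follows. Assertion (2) follows from (\ref{eq:trace}) once the constants are compared. The constant of $W\cF$ on $V_1$ is $\lambda^{n(n-1)/2}\eta(\det V_1)^{n-1}$. It equals the constant of $\cF$ on $V$, because $\eta(q)^{n(n-1)}=1$. For (3), choose $s(v)$ integral and note that the integral points of the quadric $wu=q$ have volume $1-\ell^{-n}$. \qed

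\noindent{\bf The global sum}: We return to the situation of Theorem \ref{teo:main}. Fix a non-empty finite set $S$ of finite places, containing $T$ and the places where $\pi$ is not monomial. For $\p\notin S$ write $\pi_\p=\pi(\mu_\p)$, with $E_\p$ split whenever $\pi_\p$ is a principal series. For $\p\in S$ take $E_\p$ split and $\mu_\p=(\omega_\p,1)$. These local data are not assumed to come from any global object. Put $\pi'=\bigotimes\pi(\mu_\p)$, and let $\pi'_K$ be the product of its local base changes to $K$.

Let $\Phi=\bigotimes\Phi_\p$, with $\Phi_\p=\Phi_n^\circ$ for almost all $\p$. Define
$$\Lambda(\Phi)=\sum_{R\in\cR_n(F)}\ \prod_\p O_{\Phi_\p}(R),$$
and let $\Lambda_P(\Phi)$ be the part of this sum with denominator $P$. The pairs $(P,Q)$ that contribute lie in a lattice. By the product formula, $\prod_\p\max(1,|\Res|_\p^{-1})$ is the height of the resultant, which grows polynomially on this lattice. So (\ref{eq:bound}) and the bound for $\Phi_n^\circ$ show that $\Lambda(\Phi)$ converges absolutely, and is continuous in the archimedean components of $\Phi$.

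Let $\Pi$ be an irreducible automorphic representation of $\GL(2,\A_K)$ that agrees with $\pi'_K$ away from $S$. Its central character is $\omega_K=\omega\circ N_{K/F}$. If $\Pi$ is not cuspidal, it is a constituent of the representation induced from two Hecke characters $\xi_1,\xi_2$. Looking at one unramified place gives $|\sigma(\xi_1/\xi_2)|<1$, so the induced representation is irreducible. In both cases $\Pi$ is generic and isobaric. We call $\Pi$ a {\it $c$-lift} if its conductor exponents above $S$ are at most $c$.

At the places of $S$ we need two conditions on a function $\Phi\in\cS(\cX_n)$. Both are empty for $n=0$.
\begin{enumerate}
\item $\Phi$ is {\it $m$-regular} if $\Phi$ and $W\Phi$ are supported where $P$ is separable and $\Res(P,Q)\neq0$, and if $Z(\Phi,\theta,\chi)=0$ unless every component of $\chi$ has conductor exponent at least $m$.
\item $\Phi$ is {\it $m$-good} if it is supported where $\langle v,v\rangle\neq0$ and if, for some choice of $s$ and for all $q$ and $a$, the function $\Phi^q(a,\cdot)$ is $m$-good and its image under $\cF$ is $m$-regular.
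\end{enumerate}
A global $\Phi$ has either property if all its components at $S$ do.

\begin{lema}\label{teo:voronoi}
For every $c$ there is an $m=m(c)$ with the following property. Let $P\in F[X]$ be monic and separable of degree at most $d$, and suppose that every field factor of $K=F[X]/(P)$ has a $c$-lift. Then $\Lambda_P(W\Phi)=\Lambda_P(\Phi)$ for every $m$-regular $\Phi$.
\end{lema}

\pf Let $\Pi$ be the product of the lifts. Two generic representations of $\GL(2)$ over a $p$-adic field with the same central character have the same $\gamma$-factors after twisting by any sufficiently ramified character ([JL], Proposition 3.8). For $\Pi_\PP$ and $\pi'_{K,\PP}$, with $\PP$ above $S$, the threshold $m$ can be taken independent of $K$. Indeed, only finitely many local fields occur. Over each of them, the representations of bounded conductor form finitely many families under unramified twists of the inducing data, and the threshold is uniform in such a family.

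Put $\varphi=\bigotimes O_{\Phi_\p}(\theta,\cdot)$, where $\theta$ is the class of $X$. Its component $\varphi_S$ has compact support in $K_S^\times$, so $\varphi$ lies in the Kirillov model of $\Pi$. By the local functional equation, the action of $\tau$ on $\varphi_S$ only depends on the $\gamma$-factors at the characters occurring in $\varphi_S$. So it is the same for $\Pi$ and for $\pi'_K$. By Lemma \ref{teo:kirillov}, the assertion now reads
$$\sum_{\alpha\in K^\times}(\Pi(\tau)\varphi)(\alpha)=\sum_{\alpha\in K^\times}\varphi(\alpha).$$
These sums are the values at $\tau$ and at $1$ of the automorphic form attached to $\varphi$, so they are equal. No constant terms appear for a non-cuspidal factor, since $\varphi_S$ and $\Pi(\tau)\varphi_S$ have compact support and hence vanish in the Jacquet modules. \qed

\begin{prop}\label{teo:reciprocity}
Let $n\leq d$, and suppose that every extension of $F$ of degree less than $n$ has a $c$-lift. If $\Phi$ is $m(c)$-good of rank $n$, then $\Lambda(\cF\Phi)=\Lambda(\Phi)$.
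\end{prop}

\pf We use induction on $n$, the case $n=0$ being empty. At $S$, both $\Phi$ and $\cF\Phi$ are supported where $\langle v,v\rangle\neq0$. So only fractions of the form (\ref{eq:cf}) contribute to either side. Put $\Phi^q=\bigotimes\Phi_\p^q$ for $q\in F^\times$. Applying in turn Lemma \ref{teo:euclid}, the induction hypothesis and Lemma \ref{teo:voronoi}, we get
\begin{align*}
\Lambda(\Phi)&=\sum_{q\in F^\times}\sum_{a\in F}\Lambda(\Phi^q(a,\cdot))
=\sum_{q}\sum_{a}\Lambda\big(\cF(\Phi^q(a,\cdot))\big)\\
&=\sum_{q}\sum_{a}\Lambda\big(W\cF(\Phi^q(a,\cdot))\big).
\end{align*}
By continuity of $\Lambda$, the last summand is a Schwartz function of $a\in\A_F$. Poisson summation in $a$, together with Lemma \ref{teo:euclid}, turns the double sum into $\Lambda(\cF\Phi)$. \qed

\section{{\it Phase Two}: test functions}

We first treat a place of $S$, so that $k$ is $p$-adic and $E$ is split.

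\begin{lema}\label{teo:finite}
Let $K$ and $M$ be \'etale $k$-algebras of degree $n$, and let $m\geq1$. There are a function $\Phi\in\cS(\cX_n)$ and a non-empty open set of generators $\theta$ of $K$ such that:
\begin{enumerate}
\item $\Phi$ and $W\Phi$ are $m$-good;
\item $\cF\Phi$ is $m$-regular, and is supported where $k[A]\cong M$;
\item $O_\Phi(\theta,\cdot)$ is non-zero, is independent of $\theta$, and is supported on one coset of an open subgroup of $\cO_K^\times$ of index greater than $2n$.
\end{enumerate}
\end{lema}

\pf For $x=(A,u,w)$ and $\xi=(Y,u^*,w^*)$ put $B(x,\xi)=\tr\,AY+w^*u+wu^*$. We will take $\Phi$ concentrated, in position and in frequency, at a large multiple of a suitable point $z=(x;\xi)$.

\smallskip\noindent{\it The point $z$}. Let $\cM_n$ be the variety of pairs $z=(x;\xi)$ such that $R_x\in\cR_n$ and
\begin{equation}\label{eq:moment}
[A,Y]+uw^*-u^*w=0.
\end{equation}
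This equation says that $\xi$ is $B$-orthogonal to the tangent space of the orbit of $x$. So $\cM_n$ is a vector bundle over an open subset of $\cX_n$, and it is smooth and irreducible.

Call $z$ {\it regular} if $A$ and $Y$ both have distinct eigenvalues, and each of $u,w,u^*,w^*$ is cyclic for both of them. Such points exist: take $A$ and $Y$ diagonal, and all entries of the four vectors equal to $1$. The set of regular points of $\cM_n$ is stable under the two maps
$$\cF(A,v;Y,v^*)=(-Y,v;A,v^*),\qquad W(A,v;Y,v^*)=(A,-v^*;Y,v).$$

Suppose that $wu\neq0$. In a basis formed by a basis of $\ker w$ followed by $u$, write
$$A=\begin{pmatrix}A_1&u_1\\ w_1&a\end{pmatrix},\qquad Y=\begin{pmatrix}Y_1&u_1^*\\ w_1^*&a'\end{pmatrix}.$$
The upper left block of (\ref{eq:moment}) says that $z_1=(A_1,u_1,w_1;Y_1,u_1^*,w_1^*)$ lies in $\cM_{n-1}$. Every point of $\cM_{n-1}$ is obtained in this way, because a traceless matrix whose upper left block vanishes has the form $u^*w-uw^*$. Call $z$ {\it generic} if it is regular, $wu\neq0$, and $z_1$ is generic (no condition if $n=0$). By induction on $n$, the generic points form a dense Zariski open subset of $\cM_n$.

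There is a point of $\cM_n(k)$ with $k[A]\cong K$ and $k[Y]\cong M$. To see this, take $A$ with $k[A]\cong K$ and $u$ cyclic for $A$. Let $P_M$ be the characteristic polynomial of a generator of $M$, chosen prime to $P$. Choose $w$ so that $Q=P-P_M$. Then $Y=A+uw$ has characteristic polynomial $P_M$, and (\ref{eq:moment}) holds with $u^*=Au$ and $w^*=wA$. The conditions on $k[A]$ and $k[Y]$ are open in the $p$-adic topology. Hence we can fix a point $z\in\cM_n(k)$ satisfying them, with both $z$ and $Wz$ generic.

\smallskip\noindent{\it Wave packets}. The packet at $(x_0;\xi_0)$ is the function
$$x\mapsto\psi(B(x,\xi_0))\,{\bf 1}_{\cX_n(\cO)}(x-x_0).$$
For a compact open set $\Omega\subset\cX_n\times\cX_n$ and $t\in k^\times$, let $\cS(t\Omega)$ be the span of the packets at points of $t\Omega$. It has finite dimension. Every Schwartz function is a finite combination of packets, and $t\Omega$ is stable under translation by a given bounded set once $|t|$ is large. So for large $|t|$ we may replace ${\bf 1}_{\cX_n(\cO)}$ by any member of a given finite set of Schwartz functions without leaving $\cS(t\Omega)$. In particular $\cF$ and $W$ map $\cS(t\Omega)$ into $\cS(t\cF\Omega)$ and $\cS(tW\Omega)$. We claim the following, for any point $z'\in\cM_n(k)$, for every small enough neighbourhood $\Omega$ of $z'$, and for all large $|t|$:
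\begin{enumerate}
\item[(a)] if $z'$ is regular, every $\Phi\in\cS(t\Omega)$ is $m$-regular;
\item[(b)] if $z'$ is generic, every $\Phi\in\cS(t\Omega)$ is $m$-good.
\end{enumerate}

In (a), the conditions on supports are clear. Fix $A$ in the support and a field factor $K_0$ of $k[A]$. Let $\Gamma$ be the group of elements $1+\delta$, with $\delta\in K_0$ of matrix norm at most $|t|^{-3/2}$. The substitution $u\mapsto(1+\delta)u$ preserves the support of a packet, and multiplies the packet by $\psi(w_0^*\delta u_0)$. Both $u_0$ and $w_0^*$ are cyclic for $A$, so the linear form $\delta\mapsto w_0^*\delta u_0$ on $K_0$ has norm $\asymp|t|^2$, uniformly on $t\Omega$. Thus this character of $\Gamma$ is non-trivial. The same substitution multiplies $\alpha(x)$ by $1+\delta$, and it fixes $\kappa(x)$ for large $|t|$. By (\ref{eq:mellin}), $Z(\Phi,\theta,\chi)=0$ whenever $\chi$ is trivial on $\Gamma$. This proves (a).

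For (b), note that an isometry $s(v)$ amounts to a basis of $\ker w$. Choose this basis continuous near the vector component of $z'$, and homogeneous of degree one in $v$. The coordinates $(a,x_1)$ of Lemma \ref{teo:euclid} are then the blocks of $g^{-1}Ag$, where $g/t$ stays close to a fixed invertible matrix. Restricting a packet to a fixed $v$, making this linear change of variables, fixing $a$ and integrating over $v$, we find that $\Phi^q(a,\cdot)\in\cS(t\Omega_1)$. Here $\Omega_1$ is a neighbourhood of $z'_1$ which shrinks with $\Omega$. So (b) follows by induction on $n$, applying (a) to $\cF z'_1$.

\smallskip\noindent{\it Conclusion}. Write our point as $z=(x_0;\xi_0)$, and put
$$\Phi(x)=\psi(B(x,t\xi_0))\,{\bf 1}_{\mathcal L}(x-tx_0),$$
where $\mathcal L$ is a small lattice and $|t|$ is large in terms of $\mathcal L$. Then (1) and (2) follow from (a) and (b).

If $gtx_0\in tx_0+\mathcal L$, then $\|g-1\|\ll|t|^{-1}{\rm diam}\,\mathcal L$. By (\ref{eq:moment}), the function $B(gx_0,\xi_0)$ is stationary at $g=1$. Hence, for such $g$,
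$$B(gtx_0,t\xi_0)-B(tx_0,t\xi_0)=O(({\rm diam}\,\mathcal L)^2).$$
The integrand of $O_\Phi(R_{tx_0})$ is therefore constant on its support, and $O_\Phi(R_{tx_0})\neq0$. Let $\theta\in K$ correspond to the matrix component of $tx_0$. On the support of $O_\Phi(\theta,\cdot)$, the quotient $\alpha/t^2$ tends uniformly to $\alpha(x_0)\in K^\times$ as $|t|\to\infty$. This gives the condition on the support. Finally, $O_\Phi$ is locally constant with compact support, so nothing changes when $\theta$ is moved slightly. \qed

At a real place we have no freedom to choose the twisting character, so we need a different argument. Call $A$ {\it split} if it has $n$ distinct real eigenvalues.

\begin{lema}\label{teo:real}
Let $k=\R$, let $K$ be an \'etale $\R$-algebra of degree $n$, and let $\chi$ be a quasi-character of $K^\times$ with $|\chi|=|\cdot|^\sigma$ and $|\sigma|<1/2$. There is a $\Phi\in\cS(\cX_n)$ such that $\cF\Phi$ is supported where $A$ is split, and such that $Z^*(\Phi,\theta,\chi)\neq0$ for a non-empty open set of generators $\theta$ of $K$.
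\end{lema}

\pf The condition on $\cF\Phi$ is stable under $W$. By the local functional equation we may therefore assume $0\leq\sigma<1/2$. Then $L(1/2,\pi_K\otimes\chi)$ is finite. Also $Z$ is given by (\ref{eq:mellin}) with $f=\chi$, which converges absolutely and is continuous in $\theta$. So it is enough to find one $\theta$ with $Z\neq0$. Put $\Theta(x)=\kappa(x)\chi(\alpha(x))$.

\smallskip\noindent{\it The case $K=\C$, $\theta=i$}. Take $V$ of rank two, hyperbolic if $E=\C$. The traceless part of $H(V)$ has coordinates $(j_0,j)\in\R\times\R^2$ in which $-\det J=|j|^2-j_0^2$. The split matrices are those with $|j|>|j_0|$. Those with characteristic polynomial $X^2+1$ form the hyperboloid $j_0=\pm r$, where $r=\sqrt{1+|j|^2}$, and its invariant measure is $dj/r$.

Suppose that $Z=0$ for all functions $f(A)h(v)$ such that $h$ has compact support and $\hat f$ has compact support in the split set. Fix $v$ with $\langle v,v\rangle\neq0$. Then $\Delta(J,v)$ is invertible on the whole hyperboloid. So $\Theta(J,v)$ is continuous, nowhere zero, and polynomially bounded in $J$, locally uniformly in $v$. Let $\Theta_\pm(j)$ be its values on the two sheets. By our assumption, the Fourier transform of the measure $\Theta(J,v)\,dj/r$ vanishes for $|y|>|y_0|$.

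This Fourier transform is a smooth function of $y_0$ with values in tempered distributions of $y\in\R^2$. Its value and its first derivative at $y_0=0$ are thus supported at $y=0$. This means that
$$(\Theta_++\Theta_-)/r\qquad\hbox{and}\qquad\Theta_+-\Theta_-$$
are polynomials in $j$. But $\Delta(J,v)$ is linear in $J$, so $|\Theta_\pm(j)|\asymp|j|^{2\sigma-1}$ along almost every ray. This tends to $0$, so both polynomials vanish. Hence $\Theta_\pm=0$, a contradiction.

\smallskip\noindent{\it The general case}. Write $K=\prod K_i$ with $K_i=\R$ or $\C$. Take $V=\bigoplus V_i$, an orthogonal sum, with $V_i$ a line if $K_i=\R$ and as above if $K_i=\C$. Let $A_0$ act on the $V_i$ by distinct real scalars $c_i$, and put $\mathfrak m=\bigoplus H(V_i)$. Let $\mathcal J\subset\mathfrak m$ be the product of $\{0\}$ for each real factor and of the hyperboloid for each complex factor. Let $\theta_\epsilon\in K$ have component $c_i$ at the real factors and $c_i+\epsilon\sqrt{-1}$ at the complex ones. Put
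$$\Phi_\epsilon(A,v)=f\big((A-A_0)/\epsilon\big)\,h(v),$$
where $h$ has compact support and $\hat f$ has compact support in the split set. Then $\cF\Phi_\epsilon$ has the required support.

Near $A_0$, the matrices with the characteristic polynomial of $\theta_\epsilon$ are
$$A=e^{\epsilon Y}(A_0+\epsilon J)e^{-\epsilon Y},$$
with $J\in\mathcal J$ and with $Y$ in the off-diagonal part of the Lie algebra of $U(V)$. In this chart $(A-A_0)/\epsilon$ has norm $\gg\|J\|+\|Y\|$, and it tends to $J+[Y,A_0]$ as $\epsilon\to0$. Moreover $\Theta(gx)=\kappa(\det g)\Theta(x)$, and $\Theta(A_0+\epsilon J,v)$ equals $\prod_i\Theta_i(J_i,v_i)$ up to a factor depending only on $\epsilon$. Here $\Theta_i$ is the function attached to $K_i$ and to $\chi|_{K_i^\times}$.

The matrices outside this chart contribute $O(\epsilon^N)$ to $Z$, for every $N$. Indeed, the inner integral in (\ref{eq:mellin}) and the volumes of norm balls in the outer one are polynomially bounded in $\|A\|$ and $1/\epsilon$, while $f$ is a Schwartz function. By dominated convergence there are constants $C_\epsilon$, of the size of a power of $\epsilon$, such that
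$$\lim_{\epsilon\to0}C_\epsilon\,Z(\Phi_\epsilon,\theta_\epsilon,\chi)=\int_{\mathcal J}\int_V\bar f(J)\,h(v)\prod_i\Theta_i(J_i,v_i)\,dv\,dJ,$$
where $\bar f(J)=\int_{\mathfrak m^\perp}f(J+Y)\,dY$.

The Fourier transform of $\bar f$ is $\hat f|_{\mathfrak m}$, which can be any smooth function with compact support in the split part of $\mathfrak m$. For each $i$ choose $f_i$ and $h_i$ giving a non-zero integral, with $\hat f_i$ compactly supported in the split part of $H(V_i)$. This is trivial for a real factor, and it is the previous case for a complex one. Translating $\hat f_i$ by a scalar matrix does not change $f_i$ on traceless matrices. So we can arrange that the eigenvalues occurring for different $i$ are distinct. With $\bar f=\prod f_i$ and $h=\prod h_i$ the limit is non-zero, and any small $\epsilon$ will do. \qed

\section{{\it Final Phase}: proof of Theorem \ref{teo:main}}

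We will use the converse theorem in the following form ([JL], Theorem 11.5 and Corollary 11.6; see also [CPS], Theorem 2).

\begin{teo}\label{teo:converse}
Let $K$ be a number field and $\Pi'$ an irreducible admissible generic representation of $\GL(2,\A_K)$. Assume that its central character is automorphic and that its $L$-function converges in some half-plane. Let $\Sigma$ be a finite set of finite places, and $\nu$ a character of $\prod_{\PP\in\Sigma}\cO_\PP^\times$. Suppose that for every Hecke character $\chi$ restricting to $\nu$, the functions $L(s,\Pi'\otimes\chi)$ and $L(s,\tilde\Pi'\otimes\chi^{-1})$ are entire, bounded in vertical strips, and related by the standard functional equation. Then some irreducible automorphic representation agrees with $\Pi'$ outside $\Sigma$.
\end{teo}

We prove by induction on $n\leq d$ that, for some $c$, every extension of degree at most $n$ has a $c$-lift. For $n=1$ the lift is $\pi$ itself. Assume the statement for $n-1$. Enlarge $c$ so that the base changes provided by the hypothesis of Theorem \ref{teo:main} are also $c$-lifts, and put $m=m(c)$. Choose $M_{n,\p}$ arbitrarily for $\p\in S\setminus T$. For each $\p\in S$ and each of the finitely many \'etale $F_\p$-algebras of degree $n$, fix a function as in Lemma \ref{teo:finite}, with $M=M_{n,\p}$.

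Let $K/F$ be any extension of degree $n$. For $\p\in S$, let $\Phi_\p$ be the function fixed for $K\otimes F_\p$.

\medskip\noindent{\bf Choice of $\nu$}: Let $a_\PP$ be the trace of the Satake parameter of $\pi'_K$ at an unramified place $\PP$. The Satake parameters of $\pi$ at $\p$ are bounded by $N\p^{7/64}$ (cf. [BB]). Together with the pole of $L(s,\pi\times\tilde\pi)$, this gives, as $s\to1^+$,
$$\sum_\PP|a_\PP|^2N\PP^{-s}\leq n\log\frac1{s-1}+O(1).$$
So for unitary $\chi$ the Euler product $L(s,\pi'_K\otimes\chi)$ converges absolutely for ${\rm Re}\,s>1$. Its logarithm is $\sum a_\PP\chi(\PP)N\PP^{-s}+O(1)$ as $s\to1^+$.

Suppose that $|L(s,\pi'_K\otimes\chi_j)|\gg(s-1)^{-1}$ as $s\to1^+$, for $r$ distinct unitary characters $\chi_j$. Apply the Cauchy--Schwarz inequality to $\sum_\PP a_\PP\big(\sum_j\chi_j(\PP)\big)N\PP^{-s}$. It gives $r\leq\sqrt{nr}$, so $r\leq n$. The same holds for the contragredient. Thus there are at most $2n$ unitary characters $\chi$ for which $L(s,\pi'_K\otimes\chi)$ or its dual could have a pole at $s=1$. We call them exceptional.

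Let $\mathfrak U=\prod_{\PP|S}\cO_\PP^\times$. By Lemma \ref{teo:finite}(3), there are more than $2n$ characters $\nu$ of $\mathfrak U$ such that $\prod_{\p\in S}Z(\Phi_\p,\theta,\chi_\p)\neq0$ for every $\chi$ extending $\nu$. Their conductors are bounded independently of $K$. We fix one which is not the restriction of an exceptional character.

\medskip\noindent{\bf Isolating $K$}: Let $\chi$ be a Hecke quasi-character of $K$ with $\chi|_{\mathfrak U}=\nu$ and $|\sigma(\chi)|<1/2$. At each real place of $F$ choose $\Phi_\p$ as in Lemma \ref{teo:real}. By weak approximation, there is a generator $\theta$ of $K$ lying in all the open sets of Lemmas \ref{teo:finite} and \ref{teo:real}. Let $P_0$ be its minimal polynomial. At the remaining places let $\Phi_\p$ be arbitrary, and equal to $\Phi_n^\circ$ almost everywhere.

We can now justify (\ref{eq:chain}). Its first and last equalities are Proposition \ref{teo:reciprocity}, applied to $\Phi$ and to $W\Phi$. For the second, let $P$ contribute to $\Lambda(\cF\Phi)$ or to $\Lambda(W\cF\Phi)$. Then $P$ is separable, and $F[X]/(P)$ satisfies conditions (1) and (2) of Theorem \ref{teo:main}. If $P$ is irreducible, this field has a $c$-lift by hypothesis. If not, its factors have $c$-lifts by induction. In both cases Lemma \ref{teo:voronoi} applies. Hence $\Lambda(\Phi)=\Lambda(W\Phi)$.

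Pick a finite place $\p_0\notin S$, and multiply $\Phi_{\p_0}$ by the characteristic function of the condition $P\equiv P_0\pmod{\p_0^N}$. This operation commutes with $W$, and the identity just proved holds for the new function. Letting $N\to\infty$ and using absolute convergence, we obtain $\Lambda_{P_0}(\Phi)=\Lambda_{P_0}(W\Phi)$. With $\varphi=\bigotimes O_{\Phi_\p}(\theta,\cdot)$, this is the case $y=1$ of
\begin{equation}\label{eq:theta}
\sum_{\alpha\in K^\times}\varphi(\alpha y)=\omega_K(y)\sum_{\alpha\in K^\times}(\pi'_K(\tau)\varphi)(\alpha y^{-1}),\qquad y\in\A_K^\times.
\end{equation}
The $\Phi_\p$ were arbitrary outside $S$ and the real places of $F$. So, by Lemma \ref{teo:kirillov}, (\ref{eq:theta}) holds for every $y$ which is trivial above those places. Both sides are continuous and $K^\times$-invariant in $y$. By weak approximation, (\ref{eq:theta}) holds for all $y$.

\medskip\noindent{\bf The $L$-functions}: Choose the remaining $\Phi_\p$ so that $Z^*(\Phi_\p,\theta,\chi_\p)\neq0$. This non-vanishing now holds at every place. The function in (\ref{eq:theta}) decreases rapidly both as $|y|\to\infty$ and as $|y|\to0$. So its integral $I(s)$ against $\chi|\cdot|^s$ is entire and bounded in vertical strips. Unfolding the left side gives, up to a non-zero constant and for large ${\rm Re}\,s$,
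$$I(s)=L(s+1/2,\pi'_K\otimes\chi)\prod_\p Z^*(\Phi_\p,\theta,\chi_\p|\cdot|^s),$$
where only finitely many places enter the product. Unfolding the right side gives the dual formula. Using the local functional equations, we see that $L(s+1/2,\pi'_K\otimes\chi)$ is meromorphic, satisfies the standard functional equation, and is holomorphic at $s=0$.

Now let $\chi$ be unitary, with $\chi|_{\mathfrak U}=\nu$. Applying the above to all $\chi|\cdot|^{s_0}$ with $|{\rm Re}\,s_0|<1/2$, we find that $L(s,\pi'_K\otimes\chi)$ has no pole in $0<{\rm Re}\,s<1$. It has none on the two boundary lines, by the choice of $\nu$. It has none outside, by the Euler product and the functional equation. So it is entire.

In any vertical strip, $I(s)$ and the functions $Z^*$ are quotients of bounded holomorphic functions, hence so is $L$. Since the strip can be arbitrarily wide, $\log|L|\ll_\epsilon e^{\epsilon|{\rm Im}\,s|}$ in each fixed strip, for every $\epsilon>0$. By the Phragm\'en--Lindel\"of principle, $L$ is bounded in vertical strips. Theorem \ref{teo:converse} now gives an automorphic $\Pi$ agreeing with $\pi'_K$ away from $S$.

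\medskip\noindent{\bf Closing the induction}: Comparing the functional equations of $\Pi\otimes\chi$ and $\pi'_K\otimes\chi$ gives
$$\prod_{\PP|S}\gamma(s,\Pi_\PP\otimes\chi_\PP,\psi_\PP)=\prod_{\PP|S}\gamma(s,\pi'_{K,\PP}\otimes\chi_\PP,\psi_\PP).$$
The decay of the two sides as ${\rm Re}\,s\to+\infty$ bounds the conductors of the $\Pi_\PP\otimes\chi_\PP$ in terms of those of the $\pi'_{K,\PP}\otimes\chi_\PP$. The conductor of $\nu$ is bounded independently of $K$, so the conductors of the $\Pi_\PP$ are too. This completes the induction.

We may take for $S$ the union of $T$ and the non-monomial places, if this set is not empty. If it is empty, we take in turn two different one-element sets $S$ and use strong multiplicity one. Theorem \ref{teo:main} is proved. \qed

\section{Some consequences}

An {\it $S_n$-extension} is an extension of degree $n$ whose normal closure has Galois group $S_n$.

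\begin{coro}\label{teo:generic}
Let $F$ be a number field and $\pi$ a cuspidal automorphic representation of $\GL(2,\A_F)$. Suppose that, for every $n\leq d$, $\pi$ has a base change to every $S_n$-extension of $F$ in which the real places split. Then $\pi$ has a weak base change to every extension of degree at most $d$, whatever its Galois group and signature. It agrees with the local base change at all monomial places.
\end{coro}

\pf Let $T$ consist of three places. Prescribe at them the unramified algebras with cycle types $(n)$, $(n-1,1)$ and $(2,1,\dots,1)$. A subgroup of $S_n$ containing these three types is $S_n$, so Theorem \ref{teo:main} applies. For the last assertion, repeat the argument with a disjoint set $T$ and use strong multiplicity one. \qed

For classical newforms, the hypothesis of Theorem \ref{teo:main} with $T=\emptyset$ is known. By [D2], Theorem 1.2, for every newform $f$ of weight at least $2$ and every totally real field, there is a Hilbert newform whose Galois representations are the restrictions of those of $f$. By local-global compatibility it is a base change at every place.

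\begin{coro}\label{teo:newforms}
Let $f$ be a newform of weight at least $2$ and $K$ any number field. Then $f$ has a weak base change to $K$, which agrees with the local base change at all monomial places, in particular at infinity. It is cuspidal if $f$ does not have CM.
\end{coro}

\pf Only cuspidality remains. Suppose the lift were induced from two Hecke characters. By their archimedean components, these would be algebraic after the usual normalization. So the Galois representations of $f$ would become reducible on $G_K$, which is impossible without CM (cf. [R]). \qed

Over totally real fields, residual representations are potentially modular by the work of Taylor [T]. We finish with a statement of this kind over every number field. It is weaker than Taylor's in that the extension is not Galois in general, and its local behaviour is not controlled.

\begin{coro}\label{teo:potential}
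Let $K$ be any number field, $M/K$ a finite extension, and $\bar\rho:G_K\to\GL(2,\Z/N\Z)$ a continuous representation with cyclotomic determinant, for instance the $N$-torsion of an elliptic curve over $K$. There is a finite extension $K'/K$, linearly disjoint from $M$, such that $\bar\rho|_{G_{K'}}$ has the same image as $\bar\rho$ and is modular. More precisely, it is the $N$-torsion of an elliptic curve attached, at almost all places, to a cuspidal representation of $\GL(2,\A_{K'})$ of parallel weight two.
\end{coro}

\pf Enlarge $M$ so that it is Galois over $K$ and $\bar\rho$ is trivial on $G_M$. By Hilbert's irreducibility theorem, there is a non-CM elliptic curve over $\Q$ whose mod $N$ representation $\bar\rho_0$ satisfies $\bar\rho_0(G_M)=\SL(2,\Z/N\Z)$. Let $K'$ be the fixed field of
$$\{g\in G_K:\ \bar\rho(g)=\bar\rho_0(g)\}.$$
The two representations have the same determinant, so this subgroup meets every coset of $G_M$. It therefore surjects onto $\Gal(M/K)$. This gives the disjointness and the equality of images. The curve is modular over $\Q$ by [BCDT], hence over $K'$ by Corollary \ref{teo:newforms}. \qed

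\section{Bibliography}

\noindent
[BB] Blomer, V., Brumley, F., {\it On the Ramanujan conjecture over number fields}, Annals of Math. {\bf 174} (2011) 581-605
\newline
[BCDT] Breuil, C., Conrad, B., Diamond, F., Taylor, R., {\it On the modularity of elliptic curves over $\Q$: wild $3$-adic exercises}, J. Amer. Math. Soc. {\bf 14} (2001) 843-939
\newline
[BP] Beuzart-Plessis, R., {\it A new proof of Jacquet-Rallis's fundamental lemma}, arXiv:1901.02653
\newline
[CNT] Clozel, L., Newton, J., Thorne, J., {\it Non-abelian base change for symmetric power liftings of holomorphic modular forms}, arXiv:2312.01774
\newline
[CPS] Cogdell, J., Piatetski-Shapiro, I., {\it Converse theorems for $\GL_n$}, Publ. Math. IHES {\bf 79} (1994) 157-214
\newline
[D1] Dieulefait, L., {\it Langlands base change for $\GL(2)$}, Annals of Math. {\bf 176} (2012) 1015-1038
\newline
[D2] Dieulefait, L., {\it Automorphy of ${\rm Symm}^5(\GL(2))$ and base change}, J. Math. Pures Appl. {\bf 104} (2015) 619-656
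\newline
[HM] Hida, H., Maeda, Y., {\it Non-abelian base change for totally real fields}, Pacific J. Math. {\bf 181} (1997) 189-217
\newline
[JL] Jacquet, H., Langlands, R., {\it Automorphic forms on $\GL(2)$}, Lecture Notes in Math. {\bf 114}, Springer (1970)
\newline
[JPSS] Jacquet, H., Piatetski-Shapiro, I., Shalika, J., {\it Rel\`evement cubique non normal}, C. R. Acad. Sci. Paris {\bf 292} (1981) 567-571
\newline
[JR] Jacquet, H., Rallis, S., {\it On the Gross-Prasad conjecture for unitary groups}, Clay Math. Proc. {\bf 13}, A.M.S. (2011) 205-264
\newline
[L] Langlands, R., {\it Base change for $\GL(2)$}, Annals of Math. Studies {\bf 96}, Princeton U. P. (1980)
\newline
[NV] Nelson, P., Venkatesh, A., {\it The orbit method and analysis of automorphic forms}, Acta Math. {\bf 226} (2021) 1-209
\newline
[R] Ribet, K., {\it Galois representations attached to eigenforms with Nebentypus}, Lecture Notes in Math. {\bf 601}, Springer (1977) 17-51
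\newline
[RQ] {\it Langlands base change for Hilbert modular forms over five real quadratic fields}, preprint, arXiv:2612.48876
\newline
[T] Taylor, R., {\it Remarks on a conjecture of Fontaine and Mazur}, J. Inst. Math. Jussieu {\bf 1} (2002) 125-143
\newline
[W] Waldspurger, J.-L., {\it Le lemme fondamental implique le transfert}, Compositio Math. {\bf 105} (1997) 153-236
\newline
[Z] Zhang, W., {\it Fourier transform and the global Gan-Gross-Prasad conjecture for unitary groups}, Annals of Math. {\bf 180} (2014) 971-1049

\end{document}
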